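\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}

\title[Comparison of polynomial progressions]{A Quantitative Comparison Theorem for Arbitrary Polynomial Progressions over $\Z/N\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A relation of a polynomial progression $(x+P_0(y),\dots,x+P_k(y))$ is a polynomial identity $\sum_iQ_i(x+P_i(y))=0$. We prove that the relations are a complete invariant for the problem of counting progressions modulo a large prime $N$. If two progressions, in any number of variables, have the same relations, then their counts agree for all bounded functions up to an error $O(\exp(-(\log N)^c))$. Otherwise the counts can differ by $1-o(1)$. Nothing is assumed about complexity, and neither progression has to be comparable with a linear one. We also show that an inclusion between the two spaces of relations is equivalent to an inequality between the counts.
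\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's theorem finds arithmetic progressions in dense sets, and higher order Fourier analysis explains how many there are. For linear patterns the answer is given by the counting lemma of Green and Tao \cite{GT2} and its extension by Altman \cite{A}. This paper asks what determines the count when the pattern is not linear.

\subsection{Polynomial Progressions}
A \emph{progression} is a tuple $P=(P_0,\dots,P_k)$ of distinct polynomials in $\Z[y_1,\dots,y_r]$ that vanish at the origin. For $N$ prime and $f_i\colon\Z/N\Z\to\mathbb C$, its count is
\[
\Lambda_P(f_0,\dots,f_k)=\E_{x,y}\prod_{i=0}^kf_i(x+P_i(y)).
\]
Bergelson and Leibman \cite{BL} showed that dense sets contain every progression. Asymptotic formulas for $\Lambda_P$ were found much later. Following Bourgain and Chang \cite{BC} and Dong, Li and Sawin \cite{DLS}, Peluse \cite{P} proved that the points behave independently when the polynomials $P_i-P_0$ are linearly independent. Kuca \cite{K1} showed that $(0,U(y),V(y),U(y)+V(y))$, with $U,V$ linearly independent, has asymptotically the same count as $(0,u,v,u+v)$. Leng \cite{L1} gave the first error term for this, an iterated logarithm, and improved it in \cite{L2}.

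\subsection{The Transference Problem}
Each of these theorems transfers a polynomial count to a linear one. The obstruction to doing so is the space of \emph{relations}
\[
\Rel(P)=\Big\{(Q_0,\dots,Q_k)\in\mathbb Q[t]^{k+1}:\ \sum_iQ_i(x+P_i(y))=0\text{ identically}\Big\}.
\]
A progression is called homogeneous, or transferable, if it has the same relations as its linearisation. For these, transference was proved by Kuca \cite{K2} and made quantitative by Altman and Sawhney \cite{AS}.

Many progressions are not transferable. The standard example is $(0,y,2y,y^2)$; see \cite{BGS} for a recent discussion. Others occur among the cubes $(\omega\cdot U(y))_{\omega\in\{0,1\}^s}$ considered in \cite[Conjecture 1]{L1}. Indeed, if $U_3=U_1U_2$, then
\begin{equation}\label{cube}
(x+U_1+U_2)^2-(x+U_1)^2-(x+U_2)^2+x^2=2(x+U_3)-2x,
\end{equation}
so such a cube is not counted like a linear cube. It is therefore natural to drop the requirement that one side be linear.

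\begin{question}
When do two progressions have asymptotically the same count?
\end{question}

\subsection{Main New Results}
We answer this question completely.

\begin{theorem}\label{count}
Let $P$ and $P'$ be progressions with $k+1$ terms, possibly in different numbers of variables, and let $N$ be prime.
\begin{enumerate}
\item If $\Rel(P)=\Rel(P')$, then there is $c=c(P,P')>0$ such that, for all $1$-bounded $f_0,\dots,f_k$,
\[
\Lambda_P(f_0,\dots,f_k)=\Lambda_{P'}(f_0,\dots,f_k)+O\big(\exp(-(\log N)^c)\big).
\]
\item Otherwise there are $1$-bounded $f_0,\dots,f_k$ for which the two counts differ by at least $1-O(N^{-1/2})$.
\end{enumerate}
\end{theorem}

Thus two progressions that cannot be told apart by polynomial phases $e(Q(x)/N)$ cannot be told apart at all. This is not formal, since both counts are sensitive to general nilsequences, which need not correlate with any polynomial phase. The main step is the following statement, whose terms are defined in Section 2.

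\begin{theorem}\label{nil}
Suppose that $\Rel(P)=\Rel(P')$. Let $G/\Gamma$ be a nilmanifold of degree $d$, dimension at most $m$ and complexity at most $M$. Let $g$ be an $N$-periodic polynomial sequence in $G$ with $g(0)=1$, and let $F\colon(G/\Gamma)^{k+1}\to\mathbb C$ have Lipschitz norm at most $M$. There is $C=C(P,P',d)$ such that, if $N>M^{m^C}$ is prime, then
\[
\Big|\E_{x,y}F\big((g(x+P_i(y))\Gamma)_i\big)-\E_{x,y'}F\big((g(x+P'_i(y'))\Gamma)_i\big)\Big|\le\frac1M.
\]
\end{theorem}

There is also a one-sided comparison.

\begin{theorem}\label{order}
For every $k$ and $\epsilon>0$ there is $\delta>0$ with the following property. If $\Rel(P')\subseteq\Rel(P)$ and $N$ is a prime that is large in terms of $P,P',\epsilon$, then for all $f_i\colon\Z/N\Z\to[0,1]$,
\[
\Lambda_P(f_0,\dots,f_k)\ge\epsilon\quad\Longrightarrow\quad\Lambda_{P'}(f_0,\dots,f_k)\ge\delta.
\]
If the inclusion fails, then for all large primes $N$ there are indicator functions with $\Lambda_P\gg1$ and $\Lambda_{P'}=0$.
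\end{theorem}

The hypotheses can be checked by finite linear algebra, because of the following bound.

\begin{lemma}\label{degree}
If $k\ge1$ and $(Q_i)\in\Rel(P)$, then $\deg Q_i<\binom{k+1}2$ for all $i$.
\end{lemma}

\begin{proof}
After restricting to a generic line we may take $r=1$. Pick $y_0$ at which the derivatives $a_i=\frac{dP_i}{dy}(y_0)$ are distinct. Differentiating the relation $l$ times in $y$ gives
\[
\sum_iB_{li}(\partial_x)\,Q_i(x+P_i(y_0))=0,
\]
where $B_{li}(T)=a_i^lT^l+(\text{lower terms})$. By Vandermonde's formula, $B=\det(B_{li})_{0\le l,i\le k}$ has degree exactly $\binom{k+1}2$. Multiplying by the adjugate matrix shows that $B(\partial_x)Q_i=0$. Write $B=T^aB_1$ with $B_1(0)\neq0$. The operator $B_1(\partial_x)$ is injective on polynomials, so $\deg Q_i<a$.
\end{proof}

The first corollary allows polynomials to be replaced by free variables inside any progression, linear or not.

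\begin{corollary}\label{free}
Let $R$ be a progression with $k+1\ge2$ terms and degree at most $D$ in the variables $u_1,\dots,u_r$. Suppose that $U_1,\dots,U_r\in\Z[y]$ vanish at $0$ and satisfy no nonzero polynomial equation of degree at most $D\binom{k+1}2$. Then $\Lambda_{R\circ U}=\Lambda_R+O(\exp(-(\log N)^c))$ on $1$-bounded functions.
\end{corollary}

\begin{proof}
The hypothesis makes $R\circ U$ a progression, and clearly $\Rel(R)\subseteq\Rel(R\circ U)$. Let $(Q_i)\in\Rel(R\circ U)$. In $\sum_iQ_i(x+R_i(u))$, the coefficient of each power of $x$ vanishes at $u=U(y)$. By Lemma \ref{degree} it has degree less than $D\binom{k+1}2$, so it is zero.
\end{proof}

For example, by \eqref{cube} the cube with sides $y,y^{57},y^{58}$ is not counted like a linear cube. Corollary \ref{free} shows that it is counted like the cube with sides $u,v,uv$.

The second corollary decides when two parts of a progression are asymptotically independent.

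\begin{corollary}
Let $\{0,\dots,k\}=I\sqcup J$, and let $P_I,P_J$ be the corresponding parts of $P$. The formula
\[
\Lambda_P(f_0,\dots,f_k)=\Lambda_{P_I}((f_i)_{i\in I})\,\Lambda_{P_J}((f_j)_{j\in J})+O\big(\exp(-(\log N)^c)\big)
\]
holds for some $c>0$ and all $1$-bounded functions if and only if $\sum_{i\in I}Q_i(x+P_i(y))$ is constant for every $(Q_i)\in\Rel(P)$.
\end{corollary}

\begin{proof}
The product is $\Lambda_{P'}$, where $P'_i=P_i(y)$ for $i\in I$ and $P'_j=w+P_j(y')$ for $j\in J$, with new variables $w,y'$. The relations of $P'$ are exactly those relations of $P$ whose sum over $I$ is constant.
\end{proof}

\subsection{Further Work}
It would be interesting to know whether Theorem \ref{count} holds for all progressions in $(\Z/N\Z)^n$. These are in general controlled only by box norms, so the reduction in Section 4 does not apply. A version for intervals of integers would have to take account of the real and $p$-adic distribution of the two progressions as well.

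\subsection{Bounds}
The error term in Theorem \ref{count} comes from the quasi-polynomial inverse theorem of Leng, Sah and Sawhney \cite{LSS} and from Leng's equidistribution theorem \cite{L3}. We iterate each a bounded number of times. The argument does not reach the power saving asked for in \cite{L1}. Since it compares counts with one another, it also does not by itself give a new bound for sets lacking a non-transferable progression. In Theorem \ref{order} the constant $\delta$ comes from the hypergraph removal lemma, and the threshold for $N$ is obtained by compactness.

\section{Notation}

We use the following conventions.
\begin{itemize}
\item $N$ is prime, $e(t)=e^{2\pi it}$, and unlabelled averages are over $\Z/N\Z$ in each variable.
\item A function is $1$-bounded if its modulus is at most $1$, and $\|\cdot\|_{U^s}$ is the Gowers norm on $\Z/N\Z$.
\item We write $z=(x,y)$. For a map $g$ defined on $\R$, we put
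\[
g^P(z)=\big(g(x+P_0(y)),\dots,g(x+P_k(y))\big).
\]
\item Implied constants may depend on the progressions and on the degrees of filtrations. They never depend on the dimension of a nilmanifold.
\item We always take $m\ge2$ and $M>10$. The symbol $M^*$ denotes a quantity of size at most $M^{m^{O(1)}}$, which may change from line to line.
\end{itemize}

For nilmanifolds we follow \cite{GT1,L3}. The group $G$ is a connected, simply connected nilpotent Lie group with Lie algebra $\fg$ and lattice $\Gamma$. It carries a rational filtration $G=G_0=G_1\ge\dots\ge G_{d+1}=\{1\}$, where $d$ is the \emph{degree}, and an adapted Mal'cev basis. The \emph{complexity} is the largest height of a structure constant in this basis. A subspace of $\fg$ is \emph{$M$-rational} if it has a basis whose coordinates are rationals of height at most $M$. Lipschitz norms include the supremum norm.

A map $g\colon\Z^\ell\to G$ is a \emph{polynomial sequence} if $\log g$ is a polynomial whose coefficients in degree $j$ lie in $\fg_j$. It extends to $\R^\ell$ by the same formula. It is \emph{$N$-periodic} if $g(n)\Gamma$ depends only on $n$ modulo $N$.

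The lower central series of $G$ is $G_{(1)}=G$, $G_{(s+1)}=[G,G_{(s)}]$. A \emph{horizontal character} is a continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subseteq\Z$. We also regard it as a linear form on $\fg$. A function $F$ on $G/\Gamma$ is a \emph{nilcharacter of level $s$ and frequency $\xi$} if
\[
F(hu)=e(\xi(h))F(u)\qquad(h\in G_{(s)}),
\]
where $\xi\colon G_{(s)}\to\R$ is a continuous homomorphism that vanishes on $G_{(s+1)}$ and is integral on $\Gamma\cap G_{(s)}$. The sizes $|\eta|$ and $|\xi|$ are measured in Mal'cev coordinates.

\section{An Overview of the Proof}

\subsection{Theorem \ref{nil} implies Theorem \ref{count}}
By PET induction, the difference $\Lambda_P-\Lambda_{P'}$ is controlled by some Gowers norm. If the difference is large, then each of its dual functions correlates with a nilsequence. The functions $f_i$ can therefore be replaced by nilsequences one at a time. This use of dual functions is called stashing in \cite{M2}. It was applied to a difference of two counts in \cite{PSS,AS}.

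\subsection{A Sketch of Theorem \ref{nil}}
For transferable progressions, the group in which $g^P$ equidistributes can be read off from a filtration. In general it cannot. On the torus $\R^2/\Z^2$, the sequences $(\alpha n,\alpha n^2)$ and $(\alpha n,\beta n^2)$ have the same filtration. They are distributed differently along $(0,y,2y,y^2)$, because this progression detects coincidences between coefficients of different degrees. The same difficulty arises in the work of Leibman \cite{Lei} and Kuca \cite{K2}. Nor does it help to factorise the orbit $g^P$ directly, as its factors say nothing about $g^{P'}$.

Instead we treat $\log g$ as a single point of a Lie algebra of polynomials. Groups of polynomial sequences are a familiar tool for lifting nilsequences; see \cite{M1}. We keep track of a subalgebra $\fp$ that contains this point. It need not be graded or invariant under shifts, so it can record coincidences like the one above.

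The vectors $\zeta^P(z)$ with $\zeta\in\fp$ generate the Lie algebra of a group $H$, which has two properties.
\begin{itemize}
\item By linear duality, $H$ depends on $P$ only through $\Rel(P)$. So it contains both orbits.
\item A horizontal character of $H$ that obstructs equidistribution of either orbit pulls back to characters of $\fp$. These factorise $g$ itself, and hence both orbits at once.
\end{itemize}
Lowering $\dim\fp$ one step at a time would cost an extra exponential. As in \cite{L2,L3}, we avoid this by inducting on the level of the test function.

\section{From Nilsequences to Bounded Functions}

Here we deduce Theorem \ref{count} from Theorem \ref{nil}, using Lemma \ref{pet} and Theorem \ref{inverse} below.

Put $\mathcal E=\Lambda_P-\Lambda_{P'}$, and suppose that $|\mathcal E(f_0,\dots,f_k)|\ge\delta$ with $\delta<1/10$. For part (1) it suffices to show that
\begin{equation}\label{small}
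\log N\le(\log(1/\delta))^{O(1)}.
\end{equation}
By linearity, $\mathcal E(f,f_1,\dots,f_k)=\E_xf(x)\mathcal D(x)$ for a function $\mathcal D$ with $|\mathcal D|\le2$. Cauchy--Schwarz gives
\[
\mathcal E(\overline{\mathcal D}/2,f_1,\dots,f_k)=\tfrac12\E|\mathcal D|^2\ge\delta^2/2.
\]
Apply Lemma \ref{pet} to $P$ and $P'$. Either \eqref{small} holds, or $\|\mathcal D\|_{U^s}\ge\delta^{O(1)}$ for some $s=O(1)$. In the second case Theorem \ref{inverse} gives a $1$-bounded periodic nilsequence $\phi_0$ with
\[
|\mathcal E(\phi_0,f_1,\dots,f_k)|\ge\exp\big(-(\log(1/\delta))^{O(1)}\big).
\]

Repeat this in the other $k$ positions, and take the product of the $k+1$ nilmanifolds. Bounds of this shape survive a bounded number of compositions. Unless \eqref{small} holds, we obtain functions $\phi_i(n)=F_i(g(n)\Gamma)$, with a common $N$-periodic sequence $g$ satisfying $g(0)=1$, such that
\[
|\mathcal E(\phi_0,\dots,\phi_k)|>1/M.
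\]
Here $G/\Gamma$ has degree $O(1)$, dimension at most $m$ and complexity at most $M$. The function $F_0\otimes\dots\otimes F_k$ has Lipschitz norm at most $M$. Both $m$ and $\log M$ are at most $(\log(1/\delta))^{O(1)}$. Theorem \ref{nil} now forces $N\le M^{m^C}$, which is \eqref{small}.

For part (2), we may assume that there is $(Q_i)\in\Rel(P')\setminus\Rel(P)$, and that it has integer coefficients. The polynomial
\begin{equation}\label{defect}
R(z)=\sum_iQ_i(x+P_i(y))
\end{equation}
is nonzero and vanishes at $0$, so it is nonconstant. Take $f_i(n)=e(Q_i(n)/N)$. Then $\Lambda_{P'}=1$, while $\Lambda_P=\E_ze(R(z)/N)=O(N^{-1/2})$ by Weil's bound. \qed

\section{PET Induction}

The next lemma is a standard consequence of the induction scheme of \cite{BL}; compare \cite[Proposition 2.2]{P}. We include the proof because we need it in several variables.

\begin{lemma}\label{pet}
For every progression $P$ there are $s,c>0$ such that, for all $1$-bounded functions,
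\[
|\Lambda_P(f_0,\dots,f_k)|\ll\min_i\|f_i\|_{U^s}^c+N^{-c}.
\]
\end{lemma}

\begin{proof}
We may assume that $k\ge1$ and that $N$ is large. Choose $v\in\Z^r$ at which the top homogeneous part of every difference $P_i-P_j$, $i\ne j$, is nonzero. Replace $y$ by $y+tv$, average over $t$, and fix $y$. It then suffices to treat polynomials in $(\Z/N\Z)[t]$ of bounded degree with nonconstant differences, provided that the bound is uniform in their coefficients.

By symmetry it is enough to obtain a bound in terms of $f_k$. Subtract from all the polynomials a member $P_j$ that maximises $\deg(P_k-P_j)$. After relabelling, $P_0=0$ and $P_k$ has maximal degree.

The \emph{type} of such a family lists, from the highest degree downwards, the number of distinct leading coefficients in each positive degree. Types are well ordered lexicographically. We induct on the type, allowing any number of polynomials. If $\deg P_k=1$, then the usual Cauchy--Schwarz argument for linear patterns gives the bound $\|f_k\|_{U^k}$.

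Otherwise, Cauchy--Schwarz in $x$ gives
\[
|\Lambda_P|^2\le\E_h\E_{x,t}\prod_{i=1}^kf_i(x+P_i(t))\,\overline{f_i(x+P_i(t+h))}.
\]
When $P_i$ is linear, merge its two factors into one. For all but $O(1)$ values of $h$, the resulting polynomials have nonconstant differences. The factor $f_k(x+P_k(t))$ is unchanged. There are two cases.
\begin{itemize}
\item Some $P_i$ with $i\ge1$ has a leading term different from that of $P_k$. Subtract such a $P_i$ of least degree from the new family. The type drops, and $P_k-P_i$ has maximal degree.
\item There is no such $P_i$. Then all differences in the new family have degree less than $\deg P_k$, so normalising as above lowers the type.
\end{itemize}
The new family has at most $2k$ members, so only finitely many types occur. The induction hypothesis completes the proof.
\end{proof}

\section{Equidistribution of the Nilcharacter}

Fix $G/\Gamma$ as in Theorem \ref{nil}, and let
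\[
\mathfrak P=\Big\{\zeta(t)=\sum_{j=1}^dt^j\zeta_j:\ \zeta_j\in\fg_j\Big\}.
\]
This is a nilpotent Lie algebra under the pointwise bracket, of dimension at most $dm$. We measure rationality in the basis of elements $t^jX$, where $X$ runs over the Mal'cev basis of $\fg_j$. The polynomial sequences with $g(0)=1$ are exactly those with $\log g\in\mathfrak P$.

For a rational subalgebra $\fp\subseteq\mathfrak P$, put
\[
W_P(\fp)=\operatorname{span}\{\zeta^P(z):\ \zeta\in\fp,\ z\in\R^{1+r}\}\subseteq\fg^{k+1}.
\]
Let $\fh_P(\fp)$ be the Lie algebra generated by $W_P(\fp)$, and let $H_P(\fp)$ be the corresponding group.

Suppose that $\fp$ is $M$-rational. Then $W_P(\fp)$ is spanned by the coefficients of $\zeta^P$, as $\zeta$ runs over a basis of $\fp$. Brackets of length at most $d$ in these vectors span $\fh_P(\fp)$, which is therefore $M^*$-rational. By Lemma \ref{facts},
\[
Y_P(\fp)=H_P(\fp)\Gamma^{k+1}/\Gamma^{k+1}\subseteq(G/\Gamma)^{k+1}
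\]
is a nilmanifold of complexity $M^*$. We give it the filtration $H_P(\fp)\cap G_{\lceil j/D\rceil}^{k+1}$, where $D\ge1$ bounds the degrees of $P$ and $P'$. If $\log g\in\fp$, then $g^P$ is a polynomial sequence in $H_P(\fp)$ for this filtration.

\begin{lemma}\label{same}
If $\Rel(P')\subseteq\Rel(P)$, then $H_P(\fp)\subseteq H_{P'}(\fp)$ for every $\fp$. In particular, the two groups are equal when the relations are equal.
\end{lemma}

\begin{proof}
A linear form $(\lambda_0,\dots,\lambda_k)$ on $\fg^{k+1}$ annihilates $W_P(\fp)$ exactly when
\[
(\lambda_0\circ\zeta,\dots,\lambda_k\circ\zeta)\in\Rel(P)\otimes\R\qquad\text{for all }\zeta\in\fp.
\]
Hence every form that annihilates $W_{P'}(\fp)$ also annihilates $W_P(\fp)$.
\end{proof}

Call $(\fp,g,q)$ \emph{admissible} if $\fp$ is a rational subalgebra, $\log g\in\fp$, $q$ is a positive integer, and $n\mapsto g(qn)$ is $N$-periodic. Since $P_i(0)=0$, we have $qx+P_i(qy)\in q\Z[x,y]$. So $z\mapsto g^P(qz)$ is $N$-periodic, and for $F$ on $Y_P(\fp)$ we may define
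\[
A_P(F;g,q)=\E_zF(g^P(qz)\Gamma^{k+1}).
\]
Suppose that $q\mid q'$, that $q'<N$, and that $g'(n)\Gamma=g(n)\Gamma$ for all $n\in q'\Z$. Multiplication by $q'/q$ permutes the residues modulo $N$, so
\begin{equation}\label{dilate}
A_P(F;g',q')=A_P(F;g,q)\qquad\text{for every progression }P.
\end{equation}

\begin{lemma}[Descent]\label{descent}
Let $(\fp,g,q)$ be admissible, with $\fp$ being $M$-rational and $q\le M$. Let $F$ be a nilcharacter on $Y_P(\fp)$ of level $s$ and frequency $\xi\ne0$, with $|\xi|$ and the Lipschitz norm of $F$ at most $M$. Suppose that $|A_P(F;g,q)|\ge1/M$. Then there is an admissible triple $(\fp',g',q')$ such that:
\begin{enumerate}
\item $\fp'$ is a proper $M^*$-rational subalgebra of $\fp$;
\item $q\mid q'$, $q'\le M^*$, and $g'(n)\Gamma=g(n)\Gamma$ for all $n\in q'\Z$;
\item $F$ is invariant under $H_P(\fp')_{(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
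Write $H=H_P(\fp)$. The function $F$ descends to the $s$-step group $H/H_{(s+1)}$.

\emph{Finding characters.} By periodicity, $A_P(F;g,q)$ is also the average over $\{1,\dots,tN\}^{1+r}$, for every $t$. Apply Theorem \ref{leng} for all large $t$. There are only finitely many possibilities for the resulting characters, so one of them occurs for infinitely many $t$. We obtain horizontal characters $\eta_1,\dots,\eta_b$ of $H$, with $b=O(m)$ and $|\eta_j|\le M^*$, that have two properties. First, the Taylor coefficients of each polynomial $\eta_j(g^P(qz))$ are integers. Second,
\begin{equation}\label{isotropic}
\xi([w_1,\dots,w_s])=0\qquad\text{for all }w_1,\dots,w_s\in\textstyle\bigcap_j\ker\eta_j.
\end{equation}

\emph{Pulling them back.} For $\zeta\in\fp$, let $L(\zeta)\in\R^J$ list the Taylor coefficients of all the polynomials $\eta_j(\zeta^P(qz))$. Then $J=O(m)$, the linear map $L$ has a rational matrix of height $M^*$, and $L(\log g)\in\Z^J$.

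For fixed $z$, the map $\zeta\mapsto\zeta^P(qz)$ is a homomorphism of Lie algebras from $\fp$ to $\fh_P(\fp)$. Each $\eta_j$ vanishes on brackets. Hence $L$ vanishes on $[\fp,\fp]$, and $\fp'=\ker L$ is an $M^*$-rational subalgebra.

Each $\eta_j$ vanishes on $W_P(\fp')$, and therefore on $H_P(\fp')$. Modulo $H_{(s+1)}$, the group $H_P(\fp')_{(s)}$ is generated by commutators of length $s$ in elements of $H_P(\fp')$. By \eqref{isotropic}, $\xi$ vanishes on it. This proves (3). Since $\xi\neq0$, it also shows that $\fp'\ne\fp$, which proves (1).

\emph{Factorising $g$.} The system $L(\zeta)=L(\log g)$ is solvable and has an integral right-hand side. By Cramer's rule it has a solution $\zeta\in\fp$ whose coordinates lie in $q_1^{-1}\Z$, for some $q_1\le M^*$. Put
\[
\gamma=\exp\zeta,\qquad g'=g\gamma^{-1}.
\]
By the Baker--Campbell--Hausdorff formula, $\log g'\equiv\log g-\zeta$ modulo $[\fp,\fp]$. So $\log g'\in\fp'$.

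Let $q_0$ be as in Lemma \ref{facts}(2), and set $q'=qq_0q_1$. The polynomial $\zeta$ has no constant term. So for $n\in q'\Z$ the coordinates of $\zeta(n)$ lie in $q_0\Z$, and $\gamma(n)\in\Gamma$. This gives (2), and with it admissibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
By Lemma \ref{same} we may write $H(\fp)$ and $Y(\fp)$ without naming the progression. We prove the following claim by induction on $s\le d$.

\smallskip
\emph{There is $C_s=O(1)$ with the following property. Let $(\fp,g,q)$ be admissible, with $\fp$ being $M$-rational and $q\le M$. Let $F$ be a function on $Y(\fp)$, of Lipschitz norm at most $M$, that is invariant under $H(\fp)_{(s+1)}$. If $N>M^{m^{C_s}}$, then}
\[
|A_P(F;g,q)-A_{P'}(F;g,q)|\le1/M.
\]

The theorem is the case $s=d$, $\fp=\mathfrak P$, $q=1$, with $M^*$ in place of $M$. If $s=0$, then $F$ is constant and the claim is trivial.

Let $s\ge1$. By Lemma \ref{facts}(4), $F$ is uniformly within $1/(4M)$ of a sum of at most $M_1\le M^*$ nilcharacters $F_\xi$ of level $s$. Their frequencies and Lipschitz norms are at most $M_1$. It suffices to show for each of them that
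\begin{equation}\label{each}
|A_P(F_\xi;g,q)-A_{P'}(F_\xi;g,q)|\le\frac1{2MM_1}.
\end{equation}
If $\xi=0$, then $F_\xi$ is invariant under $H(\fp)_{(s)}$, and we apply the induction hypothesis with parameter $2MM_1$. If both averages have modulus at most $1/(4MM_1)$, then \eqref{each} is immediate.

In the remaining case, apply Lemma \ref{descent}, with parameter $4MM_1$, to a progression whose average is large. This gives $(\fp',g',q')$, and $q'<N$ if $C_s$ is large enough. By \eqref{dilate}, \emph{both} averages in \eqref{each} are unchanged when $(g,q)$ is replaced by $(g',q')$. By Lemma \ref{same}, both new orbits lie in the same nilmanifold $Y(\fp')$.

The restriction of $F_\xi$ to $Y(\fp')$ has Lipschitz norm at most $M^*$ and is invariant under $H(\fp')_{(s)}$. The induction hypothesis, with a parameter $M^*\ge2MM_1$, now gives \eqref{each}. The condition it places on $N$ is $N>(M^*)^{m^{C_{s-1}}}$, so we may take $C_s=C_{s-1}+O(1)$.
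\end{proof}

\section{From Inclusions to Inequalities}

We now prove Theorem \ref{order}. We use the simplex removal lemma of Gowers and of Nagle, R\"odl, Schacht and Skokan, in the form given in \cite{T}.

For all $k\ge1$ and $\epsilon_0>0$ there is $\delta_0>0$ with the following property. Let $V_0,\dots,V_k$ be finite sets, and let $E_i\subseteq\prod_{j\ne i}V_j$. Call a point of $\prod_jV_j$ a \emph{simplex} if, for every $i$, deleting its $i$th coordinate gives a point of $E_i$. If the simplices have density at most $\delta_0$, then all of them can be destroyed by removing from each $E_i$ a set of density at most $\epsilon_0$ in $\prod_{j\neq i}V_j$.

The next lemma adapts the usual encoding of group configurations by hypergraphs; see \cite{CSV} for compact abelian groups.

\begin{lemma}\label{normal}
For all $k\ge1$ and $\epsilon>0$ there is $\delta_1(k,\epsilon)>0$ with the following property. Let a group $H$ act on a probability space $(Y,\lambda)$, preserving $\lambda$. Let $K_0,\dots,K_k$ be normal subgroups, let $B_i$ be a measurable $K_i$-invariant set, and put $B=\bigcap_iB_i$. Suppose that $w\ge0$ is bounded, that its conditional expectation on the $K_i$-invariant sets is at most $1$ for each $i$, and that $\int_Bw\,d\lambda\ge\epsilon$. Then $\lambda(B)\ge\delta_1$.
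\end{lemma}

\begin{proof}
Let $\epsilon_0=\epsilon/(4k+4)$. By normality, each function $u\mapsto w(au)$ with $a\in H$ obeys the same bounds on conditional expectations as $w$. By the Alaoglu--Birkhoff mean ergodic theorem, we can choose finite multisets $V_i\subseteq K_i$ in turn so that
\[
\int\big(\E_{v_i\in V_i}w(v_0\cdots v_iu)-1\big)_+\,d\lambda(u)\le\epsilon_0
\]
for all $v_0\in V_0,\dots,v_{i-1}\in V_{i-1}$. Then the function
\[
e_i(u)=\E_{(v_j)_{j\ne i}}\big(\E_{v_i}w(v_0\cdots v_ku)-1\big)_+
\]
has integral at most $\epsilon_0$.

By normality again, the condition $v_0\cdots v_ku\in B_i$ does not depend on $v_i$. For each $u$ it therefore defines a set $E_i\subseteq\prod_{j\neq i}V_j$. Let $\rho(u)$ be the density of simplices, and let $S(u)=\E_v(w1_B)(v_0\cdots v_ku)$. Then $\int\rho=\lambda(B)$ and $\int S\ge\epsilon$.

We always have $S\le1+e_0$. If $\rho(u)\le\delta_0$, then every simplex uses a removed point of some $E_i$, so $S(u)\le\sum_i(\epsilon_0+e_i(u))$. Integrating and using Markov's inequality gives
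\[
\epsilon\le2(k+1)\epsilon_0+\lambda(B)/\delta_0.
\]
Hence $\lambda(B)\ge\epsilon\delta_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
We may assume that $k\ge1$. Let $\delta=\frac13(\epsilon/4)^{k+1}\delta_1(k,\epsilon/5)$. Suppose that the implication fails along a sequence of primes $N\to\infty$.

\emph{Regularisation.} Fix a small $\tau>0$, and approximate each $f_i$ as follows, starting from $h=0$. While $\|f_i-h\|_{U^s}>\tau$, Theorem \ref{inverse} gives a real $1$-bounded periodic nilsequence $\phi$ with $\E(f_i-h)\phi\ge\kappa$, where $\kappa=\kappa(s,\tau)>0$. Replace $h$ by $h+\kappa\phi$, truncated to $[0,1]$. This lowers $\E|f_i-h|^2$ by at least $\kappa^2$, so the process stops after boundedly many steps.

Take the product of the nilmanifolds that occur. Pass to a subsequence, using the Arzel\`a--Ascoli theorem. We obtain a fixed nilmanifold $G/\Gamma$, fixed continuous $F_i\colon G/\Gamma\to[0,1]$, and $N$-periodic sequences $g_N$ with $g_N(0)=1$. If $s$ is as in Lemma \ref{pet} and $\tau$ is small enough, then the functions $F_i(g_N(n)\Gamma)$ have $\Lambda_P\ge\epsilon/2$ and $\Lambda_{P'}\le2\delta$.

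\emph{Equidistribution.} Consider rational subalgebras $\fp$ with the following property: for some fixed $q$ and infinitely many of our $N$, there is an admissible triple $(\fp,g'_N,q)$ with $g'_N\Gamma=g_N\Gamma$ on $q\Z$. The algebra $\mathfrak P$ has this property. Choose such a $\fp$ of least dimension, and keep only the corresponding $N$.

For each Lipschitz nilcharacter $F$ of nonzero frequency on $Y_P(\fp)$, we have $A_P(F;g_N',q)\to0$. Otherwise Lemma \ref{descent} would give infinitely often a pair $(\fp',q')$ from a finite list, contradicting minimality. By Fourier expansion and induction on the level, the orbits of $P$ equidistribute for the Haar measure $\lambda$ on $Y_P(\fp)$. Likewise the orbits of $P'$ equidistribute for the Haar measure $\lambda'$ on $Y'=Y_{P'}(\fp)$. By \eqref{dilate},
\begin{equation}\label{limits}
\int\prod_iF_i(u_i)\,d\lambda\ge\epsilon/2,\qquad\int\prod_iF_i(u_i)\,d\lambda'\le2\delta.
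\end{equation}
By Lemma \ref{same}, $\lambda$ is supported on $Y'$.

\emph{Removal.} Let $G^\circ$ be the connected subgroup of $G$ whose Lie algebra is generated by the values of the polynomials in $\fp$. Both $H_P(\fp)$ and $H'=H_{P'}(\fp)$ project onto $G^\circ$ in every coordinate. So $\lambda$ and $\lambda'$ have the same marginals. Setting $y=0$ shows that $H'$ contains the diagonal copy of $G^\circ$.

Let $K_i$ be the kernel of the $i$th projection on $H'$. Then $H'$ is the product of $K_i$ and the diagonal. Hence the $K_i$-orbit of any $u\in Y'$ contains $(u_i,\dots,u_i)$. The $K_i$-invariant functions are therefore exactly the functions of $u_i$.

The sets $B_i=\{u\in Y':F_i(u_i)>\epsilon/4\}$ are open, and $\lambda(\bigcap_iB_i)\ge\epsilon/4$ by \eqref{limits}. Convolve $\lambda$ with a continuous probability density on $H'$ supported near the identity. The result has the form $w\lambda'$ with $w$ bounded. It has the same marginals as $\lambda'$, so $w$ has conditional expectation $1$ given each $u_i$. If the support is small enough, it gives $\bigcap_iB_i$ mass at least $\epsilon/5$.

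Lemma \ref{normal} now gives $\lambda'(\bigcap_iB_i)\ge\delta_1(k,\epsilon/5)$. Thus $\int\prod_iF_i(u_i)\,d\lambda'\ge3\delta$, contradicting \eqref{limits}.

\emph{The converse.} Take $(Q_i)$ and $R$ as in \eqref{defect}. By Weil's bound, $\|R(z)/N\|_{\R/\Z}\ge1/4$ for at least a third of all $z$. Cut $\R/\Z$ into $8(k+1)$ equal arcs. There are arcs $I_0,\dots,I_k$ such that a positive proportion of these $z$ satisfy $Q_i(x+P_i(y))/N\in I_i$ for all $i$. The arc $I_0+\dots+I_k$ has length $1/8$, so it avoids $0$. The sets $\{n:Q_i(n)/N\in I_i\}$ therefore have $\Lambda_P\gg1$ and $\Lambda_{P'}=0$.
\end{proof}

\appendix

\section{The Periodic Inverse Theorem}

\begin{theorem}\label{inverse}
Let $s\ge2$ be fixed and $0<\delta<1/10$. Let $f\colon\Z/N\Z\to\mathbb C$ be $1$-bounded with $\|f\|_{U^s}\ge\delta$. Then there are $m$ and $M$, with $m,\log M\le(\log(1/\delta))^{O(1)}$, and
\begin{itemize}
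\item a nilmanifold $G/\Gamma$ of degree $O(1)$, dimension at most $m$ and complexity at most $M$,
\item an $N$-periodic polynomial sequence $g$ with $g(0)=1$,
\item a $1$-bounded function $F$ of Lipschitz norm at most $M$,
\end{itemize}
such that $|\E_nf(n)F(g(n)\Gamma)|\ge1/M$.
\end{theorem}

\begin{proof}
On an interval, and without periodicity, this is the main theorem of \cite{LSS}. Periodicity comes from the construction of Manners \cite{M1}, which we recall in order to check the bounds.

After a partition of unity and a translation, $f(n)\phi(n/N)$ has $U^s$ norm $\gg\delta$, where $\phi\colon\R\to[0,1]$ is a fixed smooth function supported in $[1/4,1/2]$. By \cite{LSS}, this product correlates on $\{0,\dots,N-1\}$ with some $F(g(n)\Gamma)$ satisfying the stated bounds.

Let $\tilde G$ be the semidirect product of the group of all polynomial sequences $p\colon\R\to G$ with a one-parameter group $(\tau_t)_{t\in\R}$, where $\tau_t^{-1}p\tau_t=p(\cdot+t)$. Let $\tilde\Gamma$ be generated by $\tau_1$ and the sequences with $p(\Z)\subseteq\Gamma$. The group $\tilde G$ is nilpotent, of step $O(1)$ and dimension $O(m)$.

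Its Lie algebra has a basis consisting of $\log\tau_1$ and the polynomials $\binom tjX$, with $X$ in the Mal'cev basis of $\fg_j$. The structure constants have height $M^*$. By Lemma \ref{facts}(2) and the Baker--Campbell--Hausdorff formula, this basis satisfies the hypothesis of Lemma \ref{facts}(3) with parameter $M^*$. So $\tilde G/\tilde\Gamma$, with its lower central series, has complexity $M^*$.

Define
\[
\tilde F(\tau_tp\tilde\Gamma)=\phi(t)F(p(0)\Gamma)\qquad(0\le t<1).
\]
Evaluation at $0$ has a bounded matrix in the above basis, and $\phi$ vanishes near $0$ and $1$. So $\tilde F$ has Lipschitz norm $M^*$.

Put $p_0(t)=g(Nt)$. The sequence $\tilde g(n)=p_0\tau_{n/N}$ is polynomial and $N$-periodic. For $0\le n<N$ it satisfies
\[
\tilde F(\tilde g(n)\tilde\Gamma)=\phi(n/N)F(g(n)\Gamma).
\]
Now undo the translation. Finally, write $\tilde g(0)=a\gamma$, with $a$ in the standard fundamental domain and $\gamma\in\tilde\Gamma$. Replace $\tilde g$ by $a^{-1}\tilde g\gamma^{-1}$ and $\tilde F$ by $\tilde F(a\,\cdot)$.
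\end{proof}

\section{Quantitative Equidistribution on Nilmanifolds}

The following facts go back to \cite{GT1}. The dependence on the dimension is worked out in the appendices of \cite{L3}. Part (4) is Fej\'er approximation on the torus coming from $G_{(s)}/G_{(s+1)}$.

\begin{lemma}\label{facts}
Let $G/\Gamma$ have degree $O(1)$, dimension $O(m)$ and complexity at most $M$.
\begin{enumerate}
\item The nilmanifold of an $M$-rational connected subgroup, and the quotient by such a subgroup if it is normal, have complexity $M^*$. This holds for any $M$-rational filtration of degree $O(1)$. Restricting, lifting or descending a function changes its Lipschitz norm by a factor of at most $M^*$.
\item There is an integer $1\le q_0\le M^*$ such that, in the Mal'cev basis, $q_0\Z^{\dim G}\subseteq\log\Gamma\subseteq q_0^{-1}\Z^{\dim G}$.
\item Conversely, consider a nilpotent Lie algebra of step $O(1)$ and dimension $O(m)$, with a basis whose structure constants have height at most $M$. If a lattice satisfies the inclusions in (2) with $q_0\le M$, then it has a Mal'cev basis of complexity $M^*$ for the lower central series. This basis is $M^*$-rational in terms of the given one.
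\item Let $F$ be invariant under $G_{(s+1)}$, with Lipschitz norm at most $M$. Then $F$ is uniformly within $1/M$ of a sum of at most $M^*$ nilcharacters of level $s$, whose frequencies and Lipschitz norms are at most $M^*$.
\end{enumerate}
\end{lemma}

The \emph{Taylor coefficients} of a polynomial on $\Z^\ell$ are its coefficients in the basis $\binom{n_1}{j_1}\cdots\binom{n_\ell}{j_\ell}$. We use Leng's theorem in its form for several parameters; see \cite{L3}, and also \cite[Section 5]{LSS}.

\begin{theorem}[Leng]\label{leng}
Let $\ell=O(1)$. Let $G/\Gamma$ be $s$-step, of degree $O(1)$, dimension $O(m)$ and complexity at most $M$. Let $g\colon\Z^\ell\to G$ be a polynomial sequence. Let $F$ be a nilcharacter of level $s$ whose frequency $\xi$ and Lipschitz norm are at most $M$. Suppose that $T$ is sufficiently large in terms of $m$ and $M$, and that
\[
|\E_{n\in\{1,\dots,T\}^\ell}F(g(n)\Gamma)|\ge1/M.
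\]
Then there are horizontal characters $\eta_1,\dots,\eta_b$, with $b\le\dim G$ and $|\eta_j|\le M^*$, such that:
\begin{itemize}
\item every Taylor coefficient of $\eta_j\circ g$ of degree $a\ge1$ is within $M^*/T^a$ of an integer;
\item $\xi([w_1,\dots,w_s])=0$ for all $w_1,\dots,w_s\in\bigcap_j\ker\eta_j$, where the bracket denotes the iterated commutator.
\end{itemize}
\end{theorem}

\end{document}
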